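\documentclass{article}
\usepackage{amsmath,amssymb,amscd,amsthm,amsfonts}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{keywords}{Keywords}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ft}{{\mathbb F}_2}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\RHom}{{\rm RHom}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Sq}{{\rm Sq}}
\newcommand{\rk}{{\rm rk}\,}
\begin{document}
\title{Strong orientation data for Calabi-Yau categories from links between families indices.}
\author{Claude}
\date{Autonomous unpublished manuscript}
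\maketitle
\begin{abstract}
Kontsevich and Soibelman's approach to Donaldson-Thomas theory needs a square root of the determinant of $\RHom(E,E)$ which is compatible with exact triangles. Cohomological Hall algebras need this compatibility to be associative. It is proved that such ``strong orientation data'' exist on every complex Calabi-Yau category of odd dimension, and in particular on every Calabi-Yau threefold.

They can be chosen commutative up to an explicit twist. The commutative ones are classified, and any orientation data in the weak sense, such as those of Joyce and Upmeier, are shown to lift to them.

The proof follows the canonical links between families indices through Serre duality, which makes the obstruction a cohomology class of a spectrum.
\begin{keywords} orientation data, Calabi-Yau category, determinant of the families index, Serre duality, cohomological Hall algebra.
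\end{keywords}
\noindent{\textbf{AMS-classification:}} Primary: 14N35, 14J32, secondary: 14F08, 19D23, 55P47.
\end{abstract}

\section{Introduction:}

Take two perfect complexes $E$ and $F$ on a compact complex Calabi-Yau threefold, both depending on a parameter in some scheme $S$. Their families index $\RHom(E,F)$ is a perfect complex on $S$; call $D(E,F)$ its determinant. Serre duality exchanges $E$ and $F$, and as three is odd it gives $D(E,F)\cong D(F,E)$. The line $K(E)=D(E,E)$, which is the virtual canonical bundle of the moduli stack, therefore satisfies
\[K(E\oplus F)\cong K(E)\otimes K(F)\otimes D(E,F)^{\otimes2}\]
``Orientation data'', introduced by Kontsevich and Soibelman in \cite{KS1} \S5, are a square root of this formula: a line $L(E)$ with square $K(E)$, such that there is an isomorphism of square roots
\begin{equation}\label{phi}
\phi\colon L(E)\otimes L(F)\otimes D(E,F)\overset\sim\longrightarrow L(E\oplus F)
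\end{equation}
and likewise for exact triangles. They are called ``strong'' \cite{JU} when $\phi$ is part of the data and is associative for three summands. The same definitions make sense in any Calabi-Yau category of odd dimension. The root $L$ is needed to define motivic invariants \cite{KS1} and the Donaldson-Thomas perverse sheaf \cite{BBBJ}. The associativity of $\phi$ is needed for that of the cohomological Hall algebra predicted in \cite{KS2}.

The existence of such data has been a standing problem since \cite{KS1}. They are available when $\RHom(E,F)$ has a preferred half, as for quivers with potential (see \cite{KS1} and \cite{Davison}) and local surfaces. For threefolds, Nekrasov and Okounkov \cite{NO} \S6 obtained a root $L$, with no compatibility. Joyce and Upmeier \cite{JU} then constructed orientation data on all compact Calabi-Yau threefolds by gauge theory, and left the strong version open. The cohomological Hall algebra has since been constructed by Kinjo, Park and Safronov \cite{KPS} and by Descombes \cite{Descombes}, assuming strong orientation data, and a commutative variant is assumed in the PBW theorem of \cite{BDIKP}. To my knowledge, neither strong data on a general compact threefold, nor weak data on a general Calabi-Yau category, were known to exist.

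The goal of this paper is to prove that \emph{strong orientation data exist on every Calabi-Yau category of odd dimension over $\C$}. They can be taken commutative in the sense of \S\ref{S:comm}, and any weak orientation data can be completed to such strong ones (see the theorem in \S\ref{S:main}). The orientation hypothesis of \cite{KPS} is thus always satisfied.

The method has parallels with Berthomieu's direct image for relative $K$-theory \cite{Berthomieu}. That construction keeps the canonical identifications (``links'') between representatives of a families index, where one would usually keep only its class. It checks that the Hodge symmetry of the fibres respects these links, which in odd dimension yields a secondary index. It also handles an exact sequence by scaling the extension to zero. Three analogous steps are carried out here, with Serre duality in the role of the Hodge operator. Their outcome is that \emph{objects equipped with a root} can be added in a commutative way, so that the obstruction to choosing roots is a cohomology class of a spectrum. Up to a Steenrod square, this class is determined by its restriction to one connected component of the moduli stack. There it vanishes, by the argument of Nekrasov and Okounkov. The Steenrod square is the Koszul sign, and it is absorbed by changing the parity of $L$.

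The classical model for the result is that a symmetric biextension of a complex abelian variety comes from a symmetric line bundle (see \cite{Breen}).

Section \ref{S:prelim} sets up determinants, links and the definitions. Section \ref{S:construction} studies the obstruction and proves the theorem. The ground field is $\C$ throughout, and no invariance of the data under autoequivalences or deformations of the category is claimed.

\section{Determinants, links and roots:}\label{S:prelim}
\subsection{Graded lines and determinants:}
\subsubsection{Conventions:}
All schemes $S$ are affine and of finite type over $\C$. A prestack is a contravariant functor from such schemes to spaces ($\infty$-groupoids). ``Commutative monoid'' means $E_\infty$-monoid; a symmetric monoidal groupoid is one.

A graded line on $S$ is a line bundle together with a locally constant parity in $\Z/2$. Exchanging two odd lines in a tensor product costs a sign. With this rule, the tensor product of a finite family of graded lines is canonically independent of the order of the factors, and such rearrangements will not be written. When a line occurs twice, its two occurrences count as different factors.

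The following properties of the determinant will be used (\cite{KM}, \cite{Knudsen}, \cite{Deligne} \S4). It associates to a perfect complex $C$ on $S$ a graded line $\det C$ of parity $\rk C$. It is functorial for isomorphisms in the derived category and commutes with base change. A finite filtration of $C$ with quotients $C_i$ gives an isomorphism $\det C\cong\bigotimes_i\det C_i$, compatible with refinement of the filtration. For a doubly filtered complex, the two filtrations can be used in either order with the same result. For a direct sum, the isomorphism does not depend on the order of the summands.

\subsubsection{Duality in odd dimension:}
Fix an odd integer $d$ and put $C^\dagger=C^\vee[-d]$.
\begin{lemma}\label{L:iota}
There is an isomorphism $\iota_C\colon\det C^\dagger\to\det C$ which is natural for isomorphisms and compatible with filtrations and base change. The composition
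\[\det C\cong\det C^{\dagger\dagger}\overset{\iota_{C^\dagger}}\longrightarrow\det C^\dagger\overset{\iota_C}\longrightarrow\det C\]
is the multiplication by $\varepsilon_0^{\,\rk C}$, for some universal sign $\varepsilon_0$.
\end{lemma}
\begin{proof}
For a vector bundle $V$ of rank $r$, trivialise $\det V^\vee\otimes\det V$ by
\[(f_1\wedge\ldots\wedge f_r)\otimes(v_r\wedge\ldots\wedge v_1)\longmapsto\det\big(f_i(v_j)\big)\]
With this ordering, the trivialisation is compatible with short exact sequences and the sign rule. It therefore extends to a trivialisation of $\det C^\vee\otimes\det C$ for perfect complexes \cite{Knudsen}. The triangle $C\to0\to C[1]$ trivialises $\det C\otimes\det C[1]$. As $d$ is odd, this also trivialises $\det C^\vee\otimes\det C^\dagger$. Cancelling $\det C^\vee$ gives $\iota_C$.

The composition in the statement is an automorphism of $\det$ compatible with filtrations and base change. A perfect complex is locally filtered by shifts of $\cO_S$, so that such an automorphism is $c^{\,\rk C}$, where $c$ is its value on $\cO$. Everything being defined over $\Z$, one has $c=\pm1$.
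\end{proof}

\subsection{Calabi-Yau families:}
\subsubsection{Definition and examples:}\label{S:examples}
Only the following features of a Calabi-Yau category will be needed.
\begin{definition}
A Calabi-Yau family of dimension $d$ is a contravariant functor associating to each $S$ a small $\cO(S)$-linear stable $\infty$-category (or pretriangulated dg category) $\cC_S$, such that:
\begin{description}
\item[] $(i)$ the morphism complexes $\RHom(E,F)$ are perfect over $S$ and commute with base change;
\item[] $(ii)$ there is given an equivalence of bi-exact functors, compatible with base change,
\[\delta_{E,F}\colon\RHom(E,F)\overset\sim\longrightarrow\RHom(F,E)^\dagger\]
such that $\delta_{F,E}$ is homotopic to the transpose of $\delta_{E,F}$, up to a fixed sign.
\end{description}
\end{definition}
The basic example comes from a smooth quasi-projective variety $X$ of dimension $d$ with trivialised canonical bundle. Then $\cC_S$ consists of the perfect complexes on $X\times S$ whose support is proper over $S$, and $\delta$ is Serre duality. For a proper dg category $\cC$ with a right Calabi-Yau structure, take the perfect modules over $\cC\otimes\cO(S)$. For a smooth dg category with a left Calabi-Yau structure, take the modules over $\cC\otimes\cO(S)$ which are perfect over $\cO(S)$ (see \cite{TV} and \cite{BD}). In all these cases $\delta$ comes from a trace $\RHom(E,E)\to\cO_S[-d]$, and its symmetry is the cyclic invariance of this trace.

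A Calabi-Yau family of odd dimension is fixed from now on. Let $\cM(S)$ be the groupoid of objects of $\cC_S$ and of their isomorphisms in the homotopy category. It is symmetric monoidal under direct sum. Higher homotopies do not act on lines, so that $\cM$ has the same line bundles as the moduli stack of objects. Put
\[D(E,F)=\det\RHom(E,F),\qquad K(E)=D(E,E),\qquad\chi(E,F)=\rk\RHom(E,F)\]
Duality gives $\chi(F,E)=-\chi(E,F)$. In particular $K(E)$ is even.

\subsubsection{Links and Serre symmetry:}
A filtration of $E$ is a diagram $0=E^0\to E^1\to\ldots\to E^n=E$ in $\cC_S$, and its quotients $E_i$ are the cones of these maps. Direct sums are a particular case. If $E$ and $F$ are filtered, $\RHom(E,F)$ is doubly filtered, whence an isomorphism
\begin{equation}\label{link}
D(E,F)\cong\bigotimes_{i,j}D(E_i,F_j)
\end{equation}
By analogy with \cite{Berthomieu}, it will be called the canonical link. Links are compatible with refinement, and with permutation of the summands of a direct sum. Define the Serre symmetry by
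\[s_{E,F}=\iota\circ\det(\delta_{E,F})\colon D(E,F)\overset\sim\longrightarrow D(F,E)\]
\begin{lemma}\label{L:serre}
$(a)$ Through the links \eqref{link}, one has $s_{E,F}=\bigotimes_{i,j}s_{E_i,F_j}$.

$(b)$ There is a sign $\varepsilon$ such that $s_{F,E}\circ s_{E,F}=\varepsilon^{\chi(E,F)}$ for all $E$ and $F$.
\end{lemma}
\begin{proof}
As $\delta$ is an equivalence of bi-exact functors, $\delta_{E,F}$ respects the double filtrations and induces the $\delta_{E_i,F_j}$ on their quotients. As $\iota$ is compatible with filtrations, $(a)$ follows.

Put $C=\RHom(E,F)$, $C'=\RHom(F,E)$ and $\delta=\delta_{F,E}\colon C'\to C^\dagger$. Then $\delta_{E,F}=\pm\,\delta^\dagger\circ b$, where $b\colon C\to C^{\dagger\dagger}$ is the biduality map. The naturality of $\iota$ reads $\det(\delta)\circ\iota_{C'}\circ\det(\delta^\dagger)=\iota_{C^\dagger}$. Thus
\[s_{F,E}\circ s_{E,F}=\iota_C\circ\det(\delta)\circ\iota_{C'}\circ\det(\delta^\dagger)\circ\det(\pm b)=\iota_C\circ\iota_{C^\dagger}\circ\det(\pm b)\]
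which equals $(\pm\varepsilon_0)^{\rk C}$ by lemma \ref{L:iota}.
\end{proof}
\begin{remark}
Another normalisation of $\iota$ with the same compatibilities multiplies $s_{E,F}$ by $c^{\chi(E,F)}$ for some $c\in\C^*$. This does not affect lemma \ref{L:serre}, which is all that will be used about $s$. The results below thus hold for each normalisation.
\end{remark}

\subsubsection{Topological realisation:}\label{S:real}
The realisation $|{\mathcal X}|$ of a prestack ${\mathcal X}$ is the homotopy colimit of the analytic spaces $S^{\rm an}$ over all maps $S\to{\mathcal X}$ (see \cite{Simpson} and \cite{Blanc}). It is left adjoint to $T\mapsto\underline T$, where $\underline T(S)={\rm Map}(S^{\rm an},T)$. It preserves finite products, because it does so on schemes and products commute with colimits in each variable. The adjunction therefore also holds for commutative monoids.

Artin's comparison theorem (\cite{SGA4} XVI 4.1) states that the \'etale cohomology of $S$ with finite constant coefficients is the singular cohomology of $S^{\rm an}$. Let $T$ be an infinite loop space with finitely many nonzero homotopy groups, all finite. By induction on its Postnikov tower, $\underline T$ is then the constant \'etale sheaf with value $T$.

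\begin{lemma}\label{L:group}
The monoid $A=\pi_0|\cM|$ is a group, and $\chi$ induces an alternating biadditive map $A\times A\to\Z$.
\end{lemma}
\begin{proof}
Each element of $A$ is the class of an object $E$ defined over $\C$. The cone of $t\cdot{\rm Id}_E$ over the affine line joins $E\oplus E[1]$ (at $t=0$) to $0$ (at $t=1$). This gives inverses. The function $\chi$ is locally constant in families, biadditive and antisymmetric, whence the second assertion.
\end{proof}
Thus $|\cM|$ is the infinite loop space of a connective spectrum $\bM$, with $\pi_0\bM=A$. (This observation is in \cite{Blanc}.) The class in $A$ of an object of $\cM(S)$ is a locally constant function on $S$.

Choose a totally ordered basis $(e_i)$ of the $\Ft$-vector space $A/2A$. Let $\lambda$ be the $\Ft$-valued bilinear form such that $\lambda(e_i,e_j)$ equals $\chi(e_i,e_j)$ if $i<j$, and vanishes otherwise. Put $q(\alpha)=\lambda(\alpha,\alpha)$. Then, modulo 2,
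\begin{equation}\label{lambda}
\lambda(\alpha,\beta)+\lambda(\beta,\alpha)=\chi(\alpha,\beta),\qquad q(\alpha+\beta)=q(\alpha)+q(\beta)+\chi(\alpha,\beta)
\end{equation}

\subsection{Roots and orientation data:}
\subsubsection{The sum of two roots:}
A root of $E\in\cM(S)$ is a graded line $L$ on $S$ with an isomorphism $o\colon L\otimes L\to K(E)$. An isomorphism of roots is an isomorphism of graded lines whose square respects $o$.

Let $E$ be filtered with quotients $E_1$ and $E_2$, having roots $(L_1,o_1)$ and $(L_2,o_2)$. Write $D_{ij}$ and $s_{ij}$ for $D(E_i,E_j)$ and $s_{E_i,E_j}$. Then
\[L_1*L_2=L_1\otimes L_2\otimes D_{12}\]
is a root of $E$, through the map
\begin{equation}\label{star}
\begin{aligned}
(L_1*L_2)^{\otimes2}&\cong L_1^{\otimes2}\otimes L_2^{\otimes2}\otimes D_{12}\otimes D_{12}\\
&\xrightarrow{\ o_1\otimes o_2\otimes1\otimes s_{12}\ }D_{11}\otimes D_{22}\otimes D_{12}\otimes D_{21}\cong K(E)
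\end{aligned}
\end{equation}
In each pair of equal factors on the first line, the left one comes from the first copy of $L_1*L_2$. The last isomorphism is the link.

This operation is associative. Indeed, for $n$ quotients, the links identify any bracketing of $L_1*\ldots*L_n$ with
\begin{equation}\label{unbiased}
\bigotimes_iL_i\otimes\bigotimes_{i<j}D_{ij}
\end{equation}
By lemma \ref{L:serre} $(a)$, the map from the square of \eqref{unbiased} to $K(E)=\bigotimes_{i,j}D_{ij}$ is the same for all bracketings: it applies the $o_i$, leaves the $D_{ij}$ of the first copy unchanged, and applies $s_{ij}$ to those of the second copy. The case $n=3$ gives the associativity isomorphism, and the case $n=4$ gives the pentagon axiom.

Let $\cR(S)$ be the groupoid of objects of $\cM(S)$ equipped with a root. It is monoidal under $(E_1,L_1)+(E_2,L_2)=(E_1\oplus E_2,L_1*L_2)$, and the projection $\cR\to\cM$ is monoidal.

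\subsubsection{Weak and strong orientation data:}
\begin{definition}\label{D:ori}
An orientation is a section $L$ of $\cR\to\cM$, i.e.\ a root $L(E)$ of each object, natural for isomorphisms and base change.

Weak orientation data are an orientation such that, parities being forgotten, the roots $L(E_1)*L(E_2)$ and $L(E_1\oplus E_2)$ are isomorphic over $\cM\times\cM$. They are considered up to isomorphism of ungraded roots.

Strong orientation data are a monoidal section of $\cR\to\cM$. This means an orientation with $L(0)$ trivialised, together with natural isomorphisms of roots $\phi\colon L(E_1)*L(E_2)\to L(E_1\oplus E_2)$ which are unital and such that the following diagram commutes:
\[\begin{CD}
L(E_1)*L(E_2)*L(E_3)@>{\phi*1}>>L(E_1\oplus E_2)*L(E_3)\\
@V{1*\phi}VV@VV{\phi}V\\
L(E_1)*L(E_2\oplus E_3)@>{\phi}>>L(E_1\oplus E_2\oplus E_3)
\end{CD}\]
\end{definition}
The weak notion is that of \cite{JU}. It is insensitive to signs in \eqref{star}, since a locally constant scalar has a square root. For the strong notion, lines are graded as in \cite{KS1} and \cite{KPS}. Roots of given parity are sections of a $\mu_2$-gerbe, so that all these data extend uniquely to a derived enhancement of the moduli stack. They also restrict to substacks stable under direct sum, such as that of coherent sheaves.

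\section{Construction of strong orientation data:}\label{S:construction}
\subsection{The sum of roots is commutative:}\label{S:comm}
Call admissible a bimultiplicative map $\kappa\colon A\times A\to\C^*$ such that
\begin{equation}\label{kappa}
\kappa(\alpha,\beta)^2=(-\varepsilon)^{\chi(\alpha,\beta)}\qquad{\text{and}}\qquad\kappa(\alpha,\beta)\kappa(\beta,\alpha)=\varepsilon^{\chi(\alpha,\beta)}
\end{equation}
Such maps exist: take $\kappa=(\sqrt{-1})^{\chi}$ if $\varepsilon=1$, and $\kappa=(-1)^\lambda$ if $\varepsilon=-1$ (see \eqref{lambda}). When $\chi$ vanishes, $\kappa=1$ is admissible.

Fix an admissible $\kappa$. For roots $L_1$ and $L_2$ of $E_1$ and $E_2$, let
\[\gamma\colon L_1\otimes L_2\otimes D_{12}\longrightarrow L_2\otimes L_1\otimes D_{21}\]
exchange the first two factors by the sign rule, and act on the third one by $\kappa(E_1,E_2)\,s_{12}$.
\begin{lemma}\label{L:sym}
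The map $\gamma$ is an isomorphism of roots over the exchange $E_1\oplus E_2\cong E_2\oplus E_1$. It makes $\cR$ symmetric monoidal, and $\cR\to\cM$ a symmetric monoidal functor.
\end{lemma}
\begin{proof}
Write $\chi$ and $\kappa$ for their values on $(E_1,E_2)$. The links identify both $K(E_1\oplus E_2)$ and $K(E_2\oplus E_1)$ with $\bigotimes_{i,j}D_{ij}$, compatibly with the exchange. One has to compare the map \eqref{star} for $(E_1,E_2)$ with the composition of $\gamma\otimes\gamma$ and the map \eqref{star} for $(E_2,E_1)$.

Both apply $o_1$ and $o_2$ to the factors $L_i^{\otimes2}$. Let $u$ be a local generator of $D_{12}$. The first map sends $u\otimes u$ to $u\otimes s_{12}u\in D_{12}\otimes D_{21}$. The second one sends it to
\[\kappa^2\,s_{12}u\otimes s_{21}s_{12}u=\kappa^2\varepsilon^\chi\,s_{12}u\otimes u\ \in\ D_{21}\otimes D_{12}\]
which the sign rule identifies with $\kappa^2(-\varepsilon)^\chi\,u\otimes s_{12}u$. The two maps agree by the first relation \eqref{kappa}.

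Applying $\gamma$ twice multiplies by $\kappa(E_1,E_2)\kappa(E_2,E_1)\varepsilon^\chi$, which is $1$ by the second relation \eqref{kappa}.

For the hexagon axiom, move $L_1$ past $L_2*L_3$, either at once or in two steps, and read the result on \eqref{unbiased}. By lemma \ref{L:serre} $(a)$ and the bimultiplicativity of $\kappa$, both ways apply $\kappa(E_1,E_2)s_{12}$ to $D_{12}$ and $\kappa(E_1,E_3)s_{13}$ to $D_{13}$, and then rearrange the factors by the sign rule. They are thus equal.
\end{proof}
\begin{definition}
Strong orientation data are commutative (with respect to $\kappa$) if they are a symmetric monoidal section of $\cR\to\cM$, i.e.\ if $\phi$ carries $\gamma$ to the map induced on $L$ by the exchange of the two summands.
\end{definition}

\subsection{The obstruction:}
\subsubsection{The obstruction as a map of spectra:}
The fibre $\cF$ of $\cR\to\cM$ over the zero object is the stack of graded lines with trivialised square, with its usual symmetric monoidal structure. \'Etale locally, such a line is determined by its parity, and its automorphisms are $\pm1$. So $\cF$ is the constant stack whose value is the Picard groupoid $\cF(\C)$.

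Let $\Phi$ be the connective spectrum associated to $\cF(\C)$. Its only nonzero homotopy groups are $\pi_0\Phi=\pi_1\Phi=\Z/2$. The symmetry acts by $-1$ on the square of an odd line, so that the Postnikov invariant of $\Phi$ is nonzero. It is therefore $\Sq^2$, the only nonzero stable operation of degree two. One gets a cofibre sequence
\begin{equation}\label{postnikov}
\Sigma H\Ft\longrightarrow\Phi\longrightarrow H\Ft\overset{\Sq^2}\longrightarrow\Sigma^2H\Ft\overset j\longrightarrow\Sigma\Phi
\end{equation}
whose first map is the inclusion of the even lines.
\begin{lemma}\label{L:obstruction}
There is a map of spectra $\omega\colon\bM\to\Sigma\Phi$ such that commutative strong orientation data correspond to null-homotopies of $\omega$.

Moreover $\omega=j\circ w$, for some class $w\in H^2(\bM,\Ft)$ whose underlying class on the space $|\cM|$ is the reduction of $c_1(K)$ modulo $2$.
\end{lemma}
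\begin{proof}
By lemma \ref{L:sym}, $\cF\to\cR\to\cM$ are maps of prestacks of commutative monoids, with trivial composition. The homotopy quotient $\cR/\cF$, given by the bar construction, is then a prestack of commutative monoids, with maps
\[\cM\longleftarrow\cR/\cF\longrightarrow B\cF\]
where $B\cF$ is the \'etale sheafification of $pt/\cF$.

For $E\in\cM(S)$, the roots of $E$ form a stack on $S$. It is locally nonempty, and $\cF$ acts on it simply transitively. The left map is therefore an equivalence after sheafification. Sheafification preserves products, so that one obtains a map of commutative monoids $\cM\to B\cF$, together with a map from $\cR$ to its homotopy fibre. Over each $E$, the latter is an equivariant map of $\cF$-torsors, hence an equivalence. Symmetric monoidal sections of $\cR\to\cM$ are thus null-homotopies of $\cM\to B\cF$ as a map of commutative monoids.

Now $B\cF$ is the constant sheaf with value $\Omega^\infty\Sigma\Phi$. By \S\ref{S:real}, the space of maps of commutative monoids $\cM\to B\cF$ is the space of maps of commutative monoids $|\cM|\to\Omega^\infty\Sigma\Phi$. By lemma \ref{L:group}, this is the space of maps of spectra $\bM\to\Sigma\Phi$. This defines $\omega$ and proves the first assertion.

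Let $\cR_q\subset\cR$ consist of the pairs $(E,L)$ where $L$ has parity $q(E)$. It is stable under sums by \eqref{lambda}. Its fibre over zero is the stack $B\mu_2$ of even lines in $\cF$. The same construction applied to $\cR_q$ gives $w\colon\bM\to\Sigma^2H\Ft$, and the inclusion of $(\cR_q,B\mu_2)$ in $(\cR,\cF)$ gives $\omega=j\circ w$. If the monoidal structure is forgotten, $\cR_q\to\cM$ is the gerbe of square roots of the line bundle $K$. By the Kummer sequence, its class is $c_1(K)$ modulo 2.
\end{proof}

\subsubsection{Vanishing on the component of the zero object:}
Let $T\subset|\cM|$ be the connected component of $0$. The next lemma is the argument of \cite{NO} \S6, in topological form.
\begin{lemma}\label{L:diagonal}
The restriction of $c_1(K)$ to $T$ vanishes modulo $2$.
\end{lemma}
\begin{proof}
The class $c=c_1(D)\in H^2(T\times T,\Z)$ vanishes on $T\times\{0\}$ and on $\{0\}\times T$, because $D(E,0)$ and $D(0,E)$ are trivial. It is invariant under the exchange of the two factors, because of $s$. Its restriction to the diagonal is $c_1(K)$.

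A class with coefficients in $\Ft$ is determined by its values on cycles. It thus suffices to work on a finite connected complex $Z$ with a pointed map to $T$. The groups $H^0(Z,\Z)$ and $H^1(Z,\Z)$ are free, so that the K\"unneth formula has no torsion product in degree two. If $(x_i)$ is a basis of $H^1(Z,\Z)$, the pull-back of $c$ to $Z\times Z$ is then $\sum_{i,j}a_{ij}\,x_i\times x_j$, for unique integers $a_{ij}$.

The exchange of the factors sends $x_i\times x_j$ to $-x_j\times x_i$. Hence $a_{ij}=-a_{ji}$, and in particular $a_{ii}=0$. The restriction to the diagonal is $2\sum_{i<j}a_{ij}\,x_i\cup x_j$.
\end{proof}

\subsubsection{Stable classes of degree two:}
\begin{lemma}\label{L:stable}
$(a)$ The map $\Sq^2\colon\Hom(A,\Ft)=H^0(HA,\Ft)\to H^2(HA,\Ft)$ is bijective.

$(b)$ If $u\in H^2(\bM,\Ft)$ restricts to zero on the space $T$, then $u=\Sq^2p$ for some $p\in H^0(\bM,\Ft)=\Hom(A,\Ft)$.
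\end{lemma}
\begin{proof}
One has $H^1(H\Z,\Ft)=0$, and $H^2(H\Z,\Ft)=\Ft$ is generated by $\Sq^2$. So $(a)$ holds for a free group, and $H^1$ vanishes in that case. A free resolution $0\to A_1\to A_0\to A\to0$ then gives an exact sequence
\[0\longrightarrow H^2(HA,\Ft)\longrightarrow\Hom(A_0,\Ft)\longrightarrow\Hom(A_1,\Ft)\]
which proves $(a)$.

Let ${\mathbf N}$ be the connected cover of $\bM$, so that $\Omega^\infty{\mathbf N}=T$ and there is a cofibre sequence ${\mathbf N}\to\bM\to HA$. The counit $\Sigma^\infty T\to{\mathbf N}$ is onto on all homotopy groups, since the composition $\pi_kT\to\pi_k\Sigma^\infty T\to\pi_k{\mathbf N}$ is the identity. It is bijective on $\pi_1$, since $\pi_1\Sigma^\infty T=H_1(T,\Z)$ and $\pi_1T$ is abelian. Its cofibre therefore has no homotopy in degrees $\leq2$, and $H^2({\mathbf N},\Ft)$ injects into $H^2(T,\Ft)$.

Thus $u$ vanishes on ${\mathbf N}$. It comes from $H^2(HA,\Ft)$, and $(b)$ follows from $(a)$.
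\end{proof}

\subsection{From direct sums to exact triangles:}
As in \cite{Berthomieu} for exact sequences of flat bundles, an extension will be scaled down to the split one. For weak orientation data this reduction is in \cite{JU}.
\begin{lemma}\label{L:triangles}
Let $(L,\phi)$ be strong orientation data. There is a unique way to extend $\phi$ to isomorphisms of roots $L(E_1)*L(E_2)\to L(E)$ for all exact triangles $E_1\to E\to E_2$, naturally and compatibly with base change. For an object filtered with quotients $E_1$, $E_2$ and $E_3$, the two resulting maps $L(E_1)*L(E_2)*L(E_3)\to L(E)$ agree.
\end{lemma}
\begin{proof}
Take a filtration $0=E^0\to\ldots\to E^n=E$ over $S$, and let $t$ be the coordinate on ${\mathbb A}^1$. Over $S\times{\mathbb A}^1$, let $\widetilde E^k$ be the cone of the map
\[\bigoplus_{i<k}E^i\longrightarrow\bigoplus_{i\leq k}E^i\]
which sends $E^i$ to $E^{i+1}$ by the given map, and to $E^i$ by $-t$. The $\widetilde E^k$ form a filtration of $\widetilde E=\widetilde E^n$ with constant quotients $E_k$. At $t=1$ it is the given filtration, and at $t=0$ it is the split filtration of $\bigoplus_kE_k$. This construction is natural and commutes with base change. If the given filtration is split, the inclusions $E_i\to E^i$ identify $\widetilde E$ with the constant family.

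Suppose that $n=2$. The roots $L(E_1)*L(E_2)$ and $L(\widetilde E)$ of $\widetilde E$ have the same parity, since they do at $t=0$. The isomorphisms between them form an \'etale double cover of $S\times{\mathbb A}^1$, which has the section $\phi$ over $t=0$. As $H^i(S\times{\mathbb A}^1,\mu_2)=H^i(S,\mu_2)$ for $i=0$ and $1$, this section extends uniquely. Its value at $t=1$ is the required isomorphism, and compatibility with base change leaves no other choice.

Suppose that $n=3$. The two maps to $L(\widetilde E)$ are isomorphisms of roots, so that they differ by a locally constant sign on $S\times{\mathbb A}^1$. At $t=0$ this sign is $1$ by definition \ref{D:ori}. It is therefore $1$ at $t=1$.
\end{proof}

\subsection{Existence and classification:}\label{S:main}
\begin{theorem*}
Consider a Calabi-Yau family of odd dimension over $\C$, and any admissible $\kappa$.
\begin{description}
\item[] $(i)$ There exist commutative strong orientation data. They extend to exact triangles, associatively for filtrations.
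\item[] $(ii)$ All commutative strong orientation data have the same parity. Their isomorphism classes form a torsor under $H^1(\bM,\Ft)$, and there is an exact sequence
\[0\longrightarrow\Ext(A,\Ft)\longrightarrow H^1(\bM,\Ft)\longrightarrow\Hom(\pi_1\bM,\Ft)\longrightarrow0\]
\item[] $(iii)$ Any weak orientation data underlie commutative strong ones. The isomorphism classes of these lifts form a torsor under $\Ext(A,\Ft)$.
\end{description}
\end{theorem*}
\begin{proof}
\underline{Existence:}

By lemmas \ref{L:obstruction} and \ref{L:diagonal}, the class $w$ restricts to zero on $T$. By lemma \ref{L:stable}, $w=\Sq^2p$ for some $p\colon\bM\to H\Ft$. Then
\[\omega=j\circ\Sq^2\circ p\]
is null-homotopic, because $\Sq^2$ and $j$ are consecutive maps in \eqref{postnikov}. Lemmas \ref{L:obstruction} and \ref{L:triangles} now give $(i)$.

\noindent\underline{Classification:}

The classes of null-homotopies of $\omega$ form a torsor under $[\bM,\Phi]$. By \S\ref{S:real}, this is the group of isomorphism classes of symmetric monoidal functors $N\colon\cM\to\cF$. It acts on orientation data by tensor product.

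Any such $N$ is even. Indeed, let $E$ be an object over $\C$. The connected algebraic group $GL_2$ acts on $E\oplus E$, hence on $N(E\oplus E)$ through $\mu_2$, and this last action must be trivial. But the exchange of the two summands belongs to $GL_2(\C)$, and it acts on $N(E\oplus E)\cong N(E)\otimes N(E)$ by $-1$ if $N(E)$ is odd.

The parity of commutative data is thus unique, and \eqref{postnikov} gives $[\bM,\Phi]=H^1(\bM,\Ft)$. The cofibre sequence ${\mathbf N}\to\bM\to HA$ yields an exact sequence
\[\begin{aligned}
0\longrightarrow\Ext(A,\Ft)\longrightarrow H^1(\bM,\Ft)&\longrightarrow\Hom(\pi_1\bM,\Ft)\\
&\longrightarrow H^2(HA,\Ft)\longrightarrow H^2(\bM,\Ft)
\end{aligned}\]
Its last map is injective. Indeed, by lemma \ref{L:stable} $(a)$, an element of its kernel is $\Sq^2p'$ for some $p'\in\Hom(A,\Ft)$. By \eqref{postnikov}, $p'$ is then the parity of some $N\colon\cM\to\cF$, so that $p'=0$. This proves $(ii)$.

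\noindent\underline{Lifting of weak data:}

Let $L'$ be weak orientation data, and $L$ commutative strong ones. As ungraded roots, they differ by a double cover of $\cM$. Its class $n\in H^1(|\cM|,\Ft)$ pulls back under the direct sum map to $n\times1+1\times n$. Adding an object $E$ is a homotopy equivalence from $T$ onto the component of $E$. A class with this property is therefore determined by its restriction to $T$, which is an element of $\Hom(\pi_1\bM,\Ft)$.

The classes underlying elements of $H^1(\bM,\Ft)$ have the same property. By $(ii)$, $n$ thus underlies some element of $H^1(\bM,\Ft)$, which is unique up to $\Ext(A,\Ft)$. Twisting $L$ by these elements gives exactly the lifts of $L'$.
\end{proof}
Applied to the examples of \S\ref{S:examples}, this gives:
\begin{corollary*}
The moduli stack of objects of a complex $3$-Calabi-Yau category (smooth with a left structure, or proper with a right structure) has strong orientation data. So have the moduli stacks of compactly supported perfect complexes, and of compactly supported coherent sheaves, on any smooth quasi-projective threefold with trivial canonical bundle. For a projective threefold, the orientation data of \cite{JU} lift to strong ones.
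\end{corollary*}
In \cite{KPS}, an associative Hall product is constructed on the cohomology of the Donaldson-Thomas perverse sheaf of the stack of compactly supported coherent sheaves on a smooth Calabi-Yau threefold, starting from strong orientation data. Together with the corollary, this provides a cohomological Hall algebra for each quasi-projective Calabi-Yau threefold, for instance for a smooth quintic.

\begin{remark}
The objects whose classes lie in a subgroup of $A$ form again a Calabi-Yau family. If $\chi$ vanishes on this subgroup, as it does for a fixed slope and a generic stability condition, the theorem applies to this family with $\kappa=1$. Commutativity of this kind is the extra hypothesis made in \cite{BDIKP}; I have not compared the sign conventions of that paper with the present ones.
\end{remark}

\end{document}
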